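# Reconstructing Bounded-Degree Graphs from Distance Queries: n^{1+o(1)} Suffices, and n polylog n Does Not

Claude

*Autonomous unpublished manuscript*

**Abstract.** A connected graph of bounded degree on $n$ known vertices is hidden behind an oracle that returns the distance between any two vertices. The best known algorithm for finding its edges is randomized and makes $n^{4/3+o(1)}$ queries. The best known lower bound is $\Omega(n\log n)$. We give a deterministic polynomial-time algorithm that makes $n^{1+O(1/\log\log n)}$ queries. We also prove that every randomized algorithm needs $n\cdot 2^{\Omega(\log^{1/6}n)}$ queries, even to verify a given graph. This settles both forms of a question of Kannan, Mathieu and Zhou: the query complexity is $n^{1+o(1)}$, and it is not $\tilde O(n)$.

## 1. Introduction

Let $G=(V,E)$ be a connected, undirected, unweighted graph with $n$ vertices and maximum degree at most $\Delta$. An algorithm knows $V$ and $\Delta$, and may query the distance $d(u,v)$ for any pair of vertices. In *reconstruction* it must output $E$. In *verification* it is given a graph on $V$ and must decide whether that graph is $G$.

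### Previous results

The following bounds are for constant $\Delta$.

- Mathieu and Zhou [MZ13] (see also [KMZ18]) gave a randomized reconstruction algorithm with $\tilde O(n^{3/2})$ queries.
- In November 2026, Buraczewski and Gawrychowski [BuG26] improved this to $n^{4/3+o(1)}$ expected queries. This is the best previous upper bound.
- Kannan, Mathieu and Zhou [KMZ15] proved a lower bound of $\Omega(n\log n/\log\log n)$. Bastide and Groenland [BaG25] raised it to $\Omega(n\log n)$, the best previous lower bound.
- Verification needs only $n^{1+o(1)}$ queries. The same holds for reconstruction with a stronger oracle that returns an entire shortest path [KMZ15].

Kannan, Mathieu and Zhou call $n^{1+o(1)}$ "near-linear". They describe the existence of a near-linear reconstruction algorithm with distance queries as "an outstanding open question" [KMZ15]. The question is also commonly posed with $\tilde O(n)$ in place of $n^{1+o(1)}$ [MZ23]. That stronger bound is known for outerplanar and chordal graphs [KMZ18], graphs of bounded treelength [BaG24], and random regular graphs [MZ23].

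### New results

**Theorem 1.** For $3\le\Delta\le\sqrt n$, a deterministic polynomial-time algorithm reconstructs every connected $n$-vertex graph of maximum degree at most $\Delta$ using
$$n^{1+O(1/\log\log_\Delta n)}$$
distance queries. This is $n^{1+O(1/\log\log n)}$ for $\Delta=\operatorname{polylog}n$, and $n^{1+o(1)}$ whenever $\Delta=n^{o(1)}$.

**Theorem 2.** Every randomized algorithm that verifies or reconstructs connected $n$-vertex graphs of maximum degree at most 22, with success probability at least $2/3$, makes $n\cdot2^{\Omega(\log^{1/6}n)}$ distance queries in expectation on some input.

To our knowledge, no deterministic algorithm with a truly subquadratic number of queries was known for general bounded-degree graphs.

### The method

The algorithm resembles the scheme that Jahanseir and Sheehy [JS18], following Clarkson, use to build net-trees. Points are inserted incrementally, and the *uninserted* points are stored in cells attached to the part already built. A new center computes distances only to points in nearby cells. Their analysis charges this work to events whose number is controlled by $n$, however large the distances are.

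Their bounds rely on doubling dimension and a random insertion order. Bounded-degree graphs need not be doubling. We use different cells, and we charge to changes in the volume of balls. The main step, Lemma 4, shows that once a ball has been inserted, its vertices can sort the uninserted vertices just beyond it into cells much narrower than the ball. These cells allow cheap range searches, which let us advance the boundary by recursively inserting smaller balls.

Several other ideas have precedents. Recursing on overlapping sets, with centers outside the set, comes from [KMZ15]. So does covering an enlarged cell by the cells of nearby vertices. Our peeling step resembles Indyk's $\ell_\infty$ data structure [Ind01]. We also use ball growing [Awe85], warm-started local search [Ald83], and distance penalties as in Ekeland's principle [Eke74]. The lower bound is a separate construction.

Logarithms are base 2, and $B(w,r)=\{v:d(w,v)\le r\}$.

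## 2. The algorithm

Put $\nu=\log_\Delta n$ and $\kappa=\lfloor(\log\nu)/16\rfloor$. If $\kappa=0$, querying all pairs proves Theorem 1. Otherwise set
$$c=16^\kappa\le\nu^{1/4},\qquad \beta=\Delta^{c+1},\qquad \gamma=\lceil n^{1/\kappa}\rceil .$$
Every ball of radius $c$ has at most $\beta$ vertices.

The algorithm marks a vertex as *inserted* only when it knows all of that vertex's neighbors. Hence every edge with an inserted endpoint is known.

### 2.1 Local search in a known graph

We will need approximate local minima of functions that are expensive to evaluate. Step-by-step descent is too slow when the diameter is large.

**Lemma 3.** Let $H$ be a known connected graph with at most $n$ vertices and maximum degree at most $\Delta$. Let $a\in V(H)$, and let $\varphi:V(H)\to\mathbb R$ be 2-Lipschitz. With $\beta\,2^{O(\log^{3/4}n)}$ evaluations of $\varphi$, one can deterministically find $w$ such that
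$$\varphi(w)\le\varphi(a)\qquad\text{and}\qquad \varphi(w')>\varphi(w)-1\ \text{ for all }w'\in B_H(w,c).$$

*Proof.* All distances and balls in this proof are in $H$. Set
$$Q=2^{\lceil\log^{1/3}n\rceil},\quad \lambda=2^{\lceil\log^{2/3}n\rceil},\quad L=\lceil\log_Q 4n\rceil,\quad \sigma=\frac1{2cL},\quad g_\ell=\frac{Q^\ell}2,\quad r_\ell=\frac{2g_\ell}\sigma .$$

We define a procedure Descend$(\psi,w,\ell)$. In every call, $\psi-\varphi$ is a known, nonnegative, $(L-\ell)\sigma$-Lipschitz function, and $\psi(w)\le\varphi(a)$. The call either halts the whole search with a solution, or returns $w'$ with $\psi(w')\le\psi(w)-g_\ell$.

We start with Descend$(\varphi,a,L)$. Since $g_L\ge 2n>\max\varphi-\min\varphi$, this call cannot return, so it finds a solution.

*Level $0$.* Evaluate $\varphi$ on $B(w,c)$. If some $w'$ there has $\varphi(w')\le\varphi(w)-1$, return it. Then $\psi$ drops by at least $1-cL\sigma=g_0$. Otherwise $w$ is a solution, because $\varphi(w)\le\psi(w)\le\varphi(a)$.

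*Level $\ell\ge1$.* Let $\psi'=\psi+\sigma d(w,\cdot)$, which is 3-Lipschitz. Call $m=|B(w,r_\ell)|$ the *volume* of the call. Say that $z\in B(w,r_\ell/2)$ is *heavy* if $|B(z,r_{\ell-1})|>m/\lambda$.

Choose a maximal set $N$ of heavy vertices whose $r_{\ell-1}$-balls are pairwise disjoint. These balls lie in $B(w,r_\ell)$, so $|N|<\lambda$. Every heavy vertex is within $2r_{\ell-1}$ of $N$.

Let $z_0$ minimize $\psi'$ on $N\cup\{w\}$. For $i=0,1,\dots$, return $z_i$ if $\psi(z_i)\le\psi(w)-g_\ell$, and otherwise set $z_{i+1}=$ Descend$(\psi',z_i,\ell-1)$. By induction,
$$\psi(z_i)\le\psi'(z_i)\le\psi'(z_0)-ig_{\ell-1}\le\psi(w)-ig_{\ell-1}.\tag{1}$$
So the subcalls satisfy the preconditions, and there are at most $Q$ of them.

*Counting calls.* If a subcall is made at $z_i$, then $\sigma d(w,z_i)=\psi'(z_i)-\psi(z_i)<g_\ell$. Thus $z_i\in B(w,r_\ell/2)$, and the subcall has volume at most $m$. If $z_i$ is not heavy, the volume is at most $m/\lambda$. If $z_i$ is heavy, then $\psi'(z_i)\ge\psi'(z_0)-6r_{\ell-1}$, and (1) gives $i\le24cL$.

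Each call therefore has at most $24cL+1$ heavy children. Each downward path in the recursion tree has at most $\log_\lambda n$ non-heavy steps. Summing over the heavy/non-heavy patterns, the number of calls at any one depth is at most
$$2^L(24cL+1)^L\,Q^{\log_\lambda n}=2^{O(\log^{2/3}n\,\log\log n)}.$$
Each call makes $O(\beta+\lambda+Q)$ evaluations of its own. ∎

### 2.2 Sorting uninserted vertices into cells

**Lemma 4.** Suppose that all of $B(a,t)$ is inserted, and that we are given a set $S\subseteq B(a,t+e)$ with $e\ge0$. Using $W|S|$ queries, where $W=n^{O(\nu^{-1/4})}$, one can compute subsets of $S$, called *cells*, such that:

1. every edge of $G[S]$ has both ends in a common cell;
2. every cell lies in a ball of radius $e+2t/c+c$.

*Proof.* The graph $H=G[B(a,t)]$ is known, as is $d(a,\cdot)$ on it. Put $s=2\beta\cdot2^{\lceil\sqrt{\log n\log\beta}\rceil}$. If $|S|\le s$, query all pairs in $S$ and output each edge as a cell.

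Otherwise let $q=\lceil|S|/s\rceil$ and $S'=S$. Repeat the following round while $|S'|\ge q$. For $w\in V(H)$ define
$$T(w)=\min\{r:|B(w,r)\cap S'|\ge q\},\qquad \varphi(w)=T(w)+(1-2/c)\,d(a,w).$$
The function $T$ is 1-Lipschitz in $G$, so $\varphi$ is 2-Lipschitz in $H$. One evaluation costs at most $|S|$ queries. Find $w$ by Lemma 3, and let
$$P=B(w,T(w))\cap S',\qquad P^+=B(w,T(w)+1)\cap S'.$$

*Case 1: $d(a,w)>t-c$.* Since $\varphi(w)\le\varphi(a)=T(a)\le t+e$,
$$T(w)\le t+e-(1-2/c)(t-c)=e+2t/c+c-2.$$
Output $P^+$ as a cell. It satisfies property 2.

*Case 2: $d(a,w)\le t-c$.* Now $B_H(w,c)=B(w,c)$. For each $w'$ in this ball, Lemma 3 gives
$$T(w')>T(w)-1-(1-2/c)c=T(w)+1-c.$$
So the set $\{w'\}\cup B(w',T(w)+1-c)$ contains at most $q$ vertices of $S'$. These sets cover $P^+$: given $v\in P^+$, follow a shortest path from $w$ to $v$ for $c$ steps, or until it ends, and call the vertex reached $w'$. Hence
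$$|P^+|\le\beta q\le\beta|P|.$$
Recurse on $P^+$.

In both cases, end the round by removing $P$ from $S'$. After the last round, recurse on what remains of $S'$.

For property 1, take an edge of $G[S]$. If some round removes one of its ends, then in the first such round both ends lie in $P^+$. Otherwise both ends lie in the remainder.

For the cost, a call has at most $s$ rounds. Its recursive subproblems have size at most $2\beta|S|/s$ each, and total size at most $\beta|S|$. The recursion depth is therefore at most $D=1+\sqrt{\log n/\log\beta}$. The sets at any one depth have total size at most $\beta^D|S|\le s|S|$. So we may take
$$W=s^2\beta\,2^{O(\log^{3/4}n)}.$$
Since $\log\beta\le2\nu^{-3/4}\log n$ and $\nu\le\log n$, this is $n^{O(\nu^{-1/4})}$. ∎

Let $\mu(w,r)$ denote the number of currently uninserted vertices in $B(w,r)$.

**Lemma 5.** Suppose we know cells of diameter at most $D$, measured in $G$. Suppose they cover every edge of $G[B(w,r)]$ whose two ends are uninserted. Then we can list $B(w,r)$, with distances from $w$, using at most $\mu(w,r+D)$ queries.

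*Proof.* Run breadth-first search from $w$. Given the layers up to $i<r$, follow all known edges out of layer $i$. Also query $d(w,v)$ for each uninserted, not yet queried $v$ that shares a cell with a vertex of layer $i$. This finds all of layer $i+1$. Every queried vertex is uninserted and lies in $B(w,r+D)$. ∎

### 2.3 Inserting a ball

The procedure Insert$(a,R)$ inserts all of $B(a,R)$. Here $a$ is uninserted and $R\ge1$ is a power of 16. The procedure is given the set $U$ of uninserted vertices in $B(a,2R)$, together with their distances from $a$.

**If $R<c^2$,** query all pairs in $U$. Each neighbor of a vertex of $B(a,R)$ is either inserted or in $U$. So we can mark all of $B(a,R)$ as inserted.

**If $R\ge c^2$,** put $b=R/c\ge c$ and $\rho_i=16^ib$. Insert $a$, whose neighbors are already determined by the known edges and the distances to $U$. For $t=0,b,\dots,R-b$, run the following phase. It starts with $B(a,t)$ inserted and ends with $B(a,t+b)$ inserted.

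1. For $i=0,\dots,\kappa-1$, apply Lemma 4 to the uninserted vertices of $B(a,t+3\rho_i)$. Call the resulting family of cells $\mathcal C_i$.
2. While $B(a,t+b)$ contains an uninserted vertex $w$, do the following.
   - For $i=0,1,\dots$, list $B(w,2\rho_i)$ using Lemma 5 and $\mathcal C_i$. Let $p_i$ be the number of queries this takes. Stop at the first $i$ with
   $$\max\{p_i,\ \mu(w,2\rho_i)\}\le\gamma\,\mu(w,\rho_i).\tag{2}$$
   - Call Insert$(w,\rho_i)$, passing the uninserted vertices just listed.

The full algorithm picks any vertex $a$ and queries all distances from it. It then calls Insert$(a,R)$, where $R$ is the least power of 16 that is at least $n$.

**Proof of Theorem 1.** We first check that each step can be carried out. For $i<\kappa$ we have $\rho_i\le R/16$. So the sets in step 1 are known subsets of $U$.

The cells of $\mathcal C_i$ lie in balls of radius $3\rho_i+2t/c+c\le6\rho_i$, so they have diameter at most $12\rho_i$. Also $B(w,2\rho_i)\subseteq B(a,t+3\rho_i)$. The set of uninserted vertices only shrinks, so Lemma 5 applies throughout the phase. It gives
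$$\max\{p_i,\mu(w,2\rho_i)\}\le\mu(w,14\rho_i)\le\mu(w,\rho_{i+1}).\tag{3}$$

If (2) fails at $i$, then (3) gives $\mu(w,\rho_{i+1})>\gamma\mu(w,\rho_i)$. Since $\mu(w,\rho_0)\ge1$ and $\gamma^\kappa\ge n$, condition (2) holds for some $i<\kappa$. The recursive call has radius at most $R/16$, and it inserts $w$. Correctness and termination follow by induction on $R$. The recursion depth is $O(\log n)$.

Define the *weight* of a call Insert$(a,R)$ as $\omega=\mu(a,R)$ at its start. By (2), $|U|\le\gamma\omega$. This also holds for the top call, where $\omega=n$. We charge three costs to a call.

- *The listings that selected it.* By (3), each unsuccessful listing cost at most $\omega$. By (2), the last one cost at most $\gamma\omega$.
- *Its own executions of step 1.* These cost at most $c\kappa W|U|$ in total.
- *Its base case, if any.* This costs at most $|U|^2\le\Delta^{2c^2}|U|\le n^{2/\sqrt\nu}|U|$.

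Apart from the initial $n-1$ queries, this accounts for every query. The charge to a call is $\omega\, n^{O(1/\log\nu)}$.

Calls at the same depth run one after another, and each inserts all the vertices counted by its weight. So their weights sum to at most $n$. Summing over the $O(\log n)$ depths gives $n^{1+O(1/\log\nu)}$ queries.

Every call has positive weight, so there are $O(n\log n)$ calls. All remaining computation consists of breadth-first searches, sorting and greedy packing, so the running time is polynomial. ∎

## 3. The lower bound

This section has its own notation.

We build a graph $G$ and add one random edge, in such a way that any fixed query is very unlikely to notice. The ends of the new edge correspond to one step $y\to x$ of a random walk. Roughly, a query involving $y$ notices the edge only if the other queried vertex is at least 2 closer to $x$ than to $y$. So we need every distance function of $G$ to be almost 1-Lipschitz along the walk. We construct these functions first and then realize them in a graph.

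### 3.1 A random walk

Let $b$ be a large integer, and put
$$\tau=b+2,\qquad L=2\tau+1,\qquad J=128L^2b,\qquad \varepsilon=2^{1-b}.$$

A *coordinate* consists of a position $z\in\mathbb Z_{2L}$ and two $b$-bit *registers*, numbered 0 and 1. For $k\in\{0,1\}$, *fence $k$* is the edge $\{kL-1,kL\}$ of the cycle $\mathbb Z_{2L}$. In one step, $z$ moves by a uniformly random sign. If it crosses fence $k$, register $k$ is replaced by a uniformly random string.

Let $X$ be the set of $J$-tuples of coordinates. Let $P$ be the transition matrix in which all coordinates step independently. Then $P$ is symmetric, $P(y,y)=0$, $P(y,x)\le2^{-J}\le\varepsilon$, and $\log|X|=O(b^4)$.

Call $g:X\to\mathbb Z$ *smooth* if $|g(x)-g(y)|\le1$ whenever $P(x,y)>0$. For $g:X\to\mathbb Z\cup\{\infty\}$, define the *defect*
$$\operatorname{def}(g)=\max_yP\big(y,\{x:g(x)+1<g(y)\}\big).$$
Call $Z\subseteq X$ *shielded* if $P(y,Z)\le\varepsilon$ for all $y\notin Z$. Singletons are shielded. Write $g|Z$ for the function equal to $g$ on $Z$ and to $\infty$ elsewhere. We use three facts.

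- If $g$ is smooth and $Z$ is shielded, then $\operatorname{def}(g|Z)\le\varepsilon$. Indeed, a violation needs $x\in Z$ and $y\notin Z$.
- $\operatorname{def}(\min_ig_i)\le\sum_i\operatorname{def}(g_i)$. Indeed, a violation for the minimum is a violation for the $g_i$ that attains it at $x$.
- In particular, capping a function by a constant does not increase its defect.

**Penalties.** Let $\operatorname{pos}_k(z)=(z-kL)\bmod 2L\in\{0,\dots,2L-1\}$. Let
$$\delta_k(z)=\min\{\operatorname{pos}_k(z),\,2L-1-\operatorname{pos}_k(z)\}$$
be the distance to fence $k$. Then $\delta_0+\delta_1=2\tau$. For $x\in X$ with positions $z_1,\dots,z_J$, put
$$\pi_{i,k}(x)=\max\{0,\tau-\delta_k(z_i)\}.$$
These functions are smooth, take values in $[0,\tau]$, and satisfy $\min\{\pi_{i,0},\pi_{i,1}\}=0$. If a step crosses fence $k$ in coordinate $i$, then $\pi_{i,k}=\tau$ at both of its ends.

**Boxes.** An *$i$-box* is obtained by choosing, in each coordinate $j\le i$, a register $k_j$ and a value for it. The box consists of all states with those values. The 0-box is $X$. Every box is shielded, since entering it requires some particular register to be redrawn to its prescribed value.

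For $x$ in a $J$-box $Z$, put $\|x\|^2=\sum_j\operatorname{pos}_{k_j}(z_j)^2$. The *level* of $x$ is $\lfloor2\|x\|^2/J\rfloor$, which is less than $8L^2$. Let $Z_\ell$ be the set of states of level $\ell$, and $Z_{<\ell}$ the set of those of lower level.

**Lemma 6.** If $Z$ is a $J$-box and $A\subseteq Z_\ell$, then $Y=Z_{<\ell}\cup A$ is shielded.

*Proof.* Since $Z$ is shielded, it suffices to consider $y\in Z\setminus Y$. Such a $y$ has level at least $\ell$. A step from $y$ that crosses one of the fences $k_j$ lands in $Z$ with conditional probability at most $2^{-b}$.

Consider a step to $x$ that crosses none of them. Let its signs be $s_j$, and let $a_j<2L$ be the values of $\operatorname{pos}_{k_j}$ at $y$. Then
$$\|x\|^2=\|y\|^2+J+2\sum_ja_js_j.$$
If $x\in Y$, then $\|x\|^2<\|y\|^2+J/2$, so $\sum_ja_js_j<-J/4$. By Hoeffding's inequality, independent uniform signs satisfy this with probability at most $\exp(-J/(128L^2))\le2^{-b}$. Adding the two cases gives $P(y,Y)\le\varepsilon$. ∎

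### 3.2 Directed distance functions

**Lemma 7.** There are an integer $C=O(b^6)$ and a digraph with $2^{O(b^6)}$ nodes and out-degree at most 3. Its nodes carry functions $g:X\to\{0,\dots,C\}$ such that:

- (a) $g\le g'+1$ for every arc $g\to g'$;
- (b) if $g(x)>0$, then $g'(x)=g(x)-1$ for some arc $g\to g'$;
- (c) $g(x)+g(y)\ge C$ whenever $x\ne y$;
- (d) $\operatorname{def}(g)\le\varepsilon$.

*Proof.* Put
$$K=8L^2(\lceil\log|X|\rceil+1),\qquad h_i=2K+J\tau+1+(J-i)\tau,\qquad C=h_0+1.$$
We first allow the value $\infty$. Every node $g$, except those of the form $0|\{x\}$, receives at most two successors $g'$, chosen so that
$$g=1+\min g'\quad\text{pointwise}.\tag{4}$$
There are four kinds of node.

*Box nodes.* These are the functions $(h_i+\pi)|Z$, where $Z$ is an $i$-box and $\pi$ is the maximum of $0$ and any subset of $\{\pi_{j,k_j}:j\le i\}$. The *root* is the constant function $h_0$.

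*Reading nodes.* Fix a box node with $i<J$. For $k\in\{0,1\}$ and a bit string $p$ of length at most $b$, define
$$F_{k,p}(x)=\begin{cases}\max\{\pi(x),\pi_{i+1,k}(x)\}&\text{if register $k$ of coordinate $i+1$ starts with }p,\\ \tau&\text{otherwise.}\end{cases}$$
This function is smooth. A step that does not cross fence $k$ in coordinate $i+1$ stays within one case, and a step that crosses it has value $\tau$ at both ends.

The reading node $(k,p)$ is $(h_i-1-|p|+F_{k,p})|Z$. Successors are assigned as follows.

- The box node has the two successors $(0,p)$ and $(1,p)$ with $p$ empty. Equation (4) holds because $\min_k\pi_{i+1,k}=0$.
- If $|p|<b$, then $(k,p)$ has successors $(k,p0)$ and $(k,p1)$. Equation (4) holds because $F_{k,p}=\min\{F_{k,p0},F_{k,p1}\}$.
- If $|p|=b$, let $Z'\subseteq Z$ be the $(i+1)$-box in which this register equals $p$. The successors are the box nodes
$$(h_{i+1}+\max\{\pi,\pi_{i+1,k}\})|Z'\qquad\text{and}\qquad h_i|Z.$$
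Equation (4) holds because $h_i-1-b=h_{i+1}+1$ and $h_i=h_{i+1}+\tau$.

*Splitting nodes.* Fix a box node $(h_J+\pi)|Z$. Build a binary tree of sets with root $Z$ and singleton leaves. Each non-singleton set in it has the form $Z_{<\ell}\cup A$ with $\emptyset\ne A\subseteq Z_\ell$.

- If $|A|>1$, split $A$ as evenly as possible into $A'$ and $A''$. The children are $Z_{<\ell}\cup A'$ and $Z_{<\ell}\cup A''$.
- If $|A|=1$, the children are $A$ and $Z_{<\ell}$.

Each internal set is the union of its children, and the depth is at most $K$. A set $Y$ at depth $t$ gives the node $(h_J+\pi-t)|Y$. Taking the children as successors satisfies (4).

*Spikes.* These are the functions $t|\{x\}$ for $0\le t\le h_J+\tau$. They include the leaves above. For $t>0$, the only successor is $(t-1)|\{x\}$.

There are $2^{O(bJ)}$ box nodes. Each gives rise to at most $2^{b+2}$ reading nodes or $2^{K+1}$ splitting nodes. Including the spikes, the total is $2^{O(b^6)}$. Every node is a smooth function restricted to a shielded set, so its defect is at most $\varepsilon$.

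Finally, replace each $g$ by $\min\{g,C\}$, and add an arc from every node to the root. Since the root is the constant $C-1$, equation (4) now holds with the minimum over all out-arcs. The capped node $0|\{x\}$ equals $C$ away from $x$, so its arc to the root satisfies (a) and (b) as well. This proves (a), (b) and (d).

For (c), a spike equals $C$ at all points but at most one. Every other node has all its values at least $h_J-K=C/2$. ∎

### 3.3 Making the graph undirected

**Lemma 8.** There is an undirected graph $\Gamma$ with $2^{O(b^6)}$ vertices and maximum degree at most 20. Its vertices $w$ carry functions $f_w:X\to\{0,\dots,C\}$ such that:

- (a′) $\|f_w-f_{w'}\|_\infty\le1$ for every edge $ww'$;
- (b′) if $f_w(x)>0$, then $f_{w'}(x)=f_w(x)-1$ for some neighbor $w'$;
- (c′) if $f_w(x)=0$, then $f_w(y)=C$ for all $y\ne x$;
- (d′) $\operatorname{def}(f_w)\le(C+1)\varepsilon$.

*Proof.* A *history* is a walk $\omega=(g_m\to\dots\to g_1\to g_0)$, with $0\le m\le C$, in the digraph of Lemma 7. Let $M=2^{O(b^6)}$ be the number of histories, and put
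$$f_\omega=\min_{0\le t\le m}(t+g_t).$$

Property (d′) follows from (d). If $f_\omega(x)=0$, then $g_0(x)=0$, so $g_t(x)\le t$ by (a). Then (c) gives $t+g_t(y)\ge C$ for all $y\neq x$, which proves (c′).

Give each history at most four outgoing arcs.

- A *push* appends an arc $g_0\to g'$. If the length would exceed $C$, it also drops the oldest node, whose term would exceed $C$ anyway. The new function is $\min\{g',f_\omega+1\}$. This is within 1 of $f_\omega$, because $g'\ge g_0-1\ge f_\omega-1$.
- A *pop*, available when $m\ge1$, deletes $g_0$. It reverses a push, so it also changes the function by at most 1.

Suppose $f_\omega(x)>0$. If the minimum at $x$ is attained at $t=0$, then a push decreases it, by (b). Otherwise the pop does.

It remains to bound the in-degrees. Define
$$\theta(\omega)=\sum_{t\ge0}8^{-t}\cdot\#\{\text{walks of length $t$ in the history digraph ending at }\omega\}.$$
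There are at most $4^tM$ walks of length $t$, so $\sum_\omega\theta(\omega)\le2M$. Moreover,
$$\theta(\omega')=1+\tfrac18\sum_{\omega\to\omega'}\theta(\omega).$$

Make $\lceil\theta(\omega)\rceil\le2\theta(\omega)$ copies of each $\omega$, all carrying $f_\omega$. For each arc $\omega\to\omega'$, join each copy of $\omega$ to one copy of $\omega'$. The copies of $\omega'$ receive at most $16\theta(\omega')$ edges in total, so we can arrange that each receives at most 16. Discard loops and repeated edges. The resulting graph has at most $3M$ vertices and maximum degree at most 20, and it satisfies (a′) and (b′). ∎

### 3.4 The hard graph

Fix an integer $h\ge\log|V(\Gamma)|$, and put $\Lambda=C+4h$. For $x\in X$ let $Y_x=\{w:f_w(x)=0\}$. These sets are nonempty by (b′) and pairwise disjoint by (c′). For each $x$, add the following to $\Gamma$:

- an *inner tree* with a new root $r_x$ and at most two children per node, whose leaves are exactly the vertices of $Y_x$, all at depth $h$;
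- an *outer tree*, which is a complete binary tree of depth $h$ with the same root $r_x$;
- at each leaf of the outer tree, a pendant path of $\Lambda$ new vertices, called a *leg*.

The new vertices form *gadget $x$*. The free end of a leg is a *tip of type $x$*, and the leaf from which the leg hangs is its *foot*. There are $N=2^h|X|$ tips, and at most $N(\Lambda+4)$ vertices in all.

Given a large $n$, take $b=\lfloor c_0\log^{1/6}n\rfloor$ for a small constant $c_0>0$. Take the largest $h$ with $N(\Lambda+4)\le n$. If $c_0$ is small enough, then $h\ge\log|V(\Gamma)|$, as required. Also $\Lambda=O(b^6)$, and maximality of $h$ gives $N=\Omega(n/b^6)$.

Pad the graph to exactly $n$ vertices by hanging a path from one vertex of $\Gamma$. Call the result $G$. Its maximum degree is at most 22.

For $w\in V(\Gamma)$ and $y\in X$ we claim that
$$d(w,r_y)=f_w(y)+h.\tag{5}$$
The upper bound follows from (b′), and it also shows that $G$ is connected. For the lower bound, consider the function that equals

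- $f_w(y)+h$ at each $w\in V(\Gamma)$;
- $C+h$ on every gadget other than gadget $y$;
- the depth on the inner tree of $y$, and $0$ on the rest of gadget $y$;
- its value at the attachment vertex, on the padding.

By (a′) and (c′), this function is 1-Lipschitz on $G$. It vanishes at $r_y$, which proves (5).

Now choose a uniformly random tip $\eta$, and let $y$ be its type. Draw $x$ from $P(y,\cdot)$, and let $\xi$ be a uniformly random tip of type $x$. Note that $x\ne y$. Since $P$ is symmetric, $(\xi,\eta)$ and $(\eta,\xi)$ have the same distribution. Let $G'=G+\xi\eta$, which also has maximum degree at most 22. Write $d$ and $d'$ for distances in $G$ and $G'$.

**Lemma 9.** For all vertices $u,v$,
$$\Pr[d'(u,v)\ne d(u,v)]\le4(C+1)\varepsilon/N.$$

*Proof.* We first show that, for every vertex $u$,
$$\Pr[\,d(u,\xi)+1<d(u,\eta)\mid\eta\,]\le(C+1)\varepsilon.\tag{6}$$
If $u\in V(\Gamma)$, then by (5) its distance to any tip of type $x$ is $f_u(x)+2h+\Lambda$. So (6) follows from (d′). A padding vertex behaves like its attachment vertex.

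Suppose instead that $u$ is in gadget $x'$. Every path out of this gadget passes through $Y_{x'}$. By (5) and (c′), all tips of other types are at distance exactly $d(u,Y_{x'})+C+2h+\Lambda$ from $u$. Tips of type $x'$ are no farther. So the event in (6) requires $x=x'$, which has probability at most $\varepsilon$. This proves (6).

Now suppose $d'(u,v)<d(u,v)$. A shortest $u$–$v$ path in $G'$ then uses the edge $\xi\eta$. It cannot run from one foot through both legs to the other foot. That segment would have length $2\Lambda+1$, whereas by (5) the feet are at distance at most $C+4h=\Lambda$. So the path ends inside one of the two legs.

Up to exchanging $u$ with $v$ and $\xi$ with $\eta$, which gives four cases, the path is $u\cdots\xi\,\eta\cdots v$ with $v$ on the leg of $\eta$. Then
$$d(u,\xi)+1+d(\eta,v)<d(u,v)\le d(u,\eta)+d(\eta,v),$$
so the event in (6) occurs. The fixed vertex $v$ lies on the leg of $\eta$ with probability at most $1/N$. By (6), each of the four cases has probability at most $(C+1)\varepsilon/N$. ∎

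**Proof of Theorem 2.** A verification algorithm that is given $G$ must distinguish the oracle for $G$ from the oracle for $G'$ with advantage at least $1/3$. So must a reconstruction algorithm. Let $q$ be the algorithm's expected number of queries when the hidden graph is $G$.

Fix its random bits. Its queries on $G$ then form a fixed list, independent of $(\xi,\eta)$. Its run on $G'$ is identical unless the answer to one of those queries changes. Lemma 9, a union bound, and averaging over the random bits give $1/3\le4q(C+1)\varepsilon/N$. Therefore
$$q\ge\frac{N}{12(C+1)\varepsilon}=\Omega\!\left(\frac{n\,2^b}{b^{12}}\right)=n\cdot2^{\Omega(\log^{1/6}n)}.\qquad∎$$

The same proof applies to an oracle that returns an arbitrary shortest path. On $G'$, such an oracle may answer exactly as on $G$ whenever the distance is unchanged. So neither of the two $n^{1+o(1)}$ bounds of [KMZ15] can be improved to $\tilde O(n)$.

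## 4. What remains open

For every constant $\Delta\ge22$, both the deterministic and the randomized query complexity of reconstruction lie between $n\cdot2^{\Omega(\log^{1/6}n)}$ and $n\cdot2^{O(\log n/\log\log n)}$. We do not determine the subpolynomial factor. We also do not prove the lower bound for degree bounds below 22.

## References

- [Ald83] D. Aldous. Minimization algorithms and random walk on the d-cube. *Annals of Probability*, 1983.
- [Awe85] B. Awerbuch. Complexity of network synchronization. *Journal of the ACM*, 1985.
- [BaG24] P. Bastide and C. Groenland. Quasi-linear distance query reconstruction for graphs of bounded treelength. IPEC 2024. arXiv:2410.12594.
- [BaG25] P. Bastide and C. Groenland. Optimal distance query reconstruction for graphs without long induced cycles. arXiv:2306.05979. Journal version in *Random Structures & Algorithms*, 2025.
- [BuG26] A. Buraczewski and P. Gawrychowski. Better bounds for graph reconstruction. arXiv:2611.12619, 2026.
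- [Eke74] I. Ekeland. On the variational principle. *Journal of Mathematical Analysis and Applications*, 1974.
- [Ind01] P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. *Journal of Computer and System Sciences*, 2001.
- [JS18] M. Jahanseir and D. R. Sheehy. Randomized incremental construction of net-trees. arXiv:1809.01308, 2018.
- [KMZ15] S. Kannan, C. Mathieu and H. Zhou. Near-linear query complexity for graph inference. ICALP 2015. arXiv:1402.4037.
- [KMZ18] S. Kannan, C. Mathieu and H. Zhou. Graph reconstruction and verification. *ACM Transactions on Algorithms* 14(4), 2018.
- [MZ13] C. Mathieu and H. Zhou. Graph reconstruction via distance oracles. ICALP 2013. arXiv:1304.6588.
- [MZ23] C. Mathieu and H. Zhou. A simple algorithm for graph reconstruction. *Random Structures & Algorithms*, 2023. arXiv:2112.04549.
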